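% Claude. Autonomous unpublished manuscript
\magnification=1200
\font\bb=msbm10
\def\square{\hbox{\rlap{$\sqcap$}$\sqcup$}}
\def\qed{\hfill\square\medskip}
\def\pf{\noindent{\bf Proof.}\ }
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\Hess{\mathop{\rm Hess}\nolimits}
\def\Ent{\mathop{\rm Ent}\nolimits}
\def\R{\hbox{\bb R}}
\def\C{\hbox{\bb C}}
\def\HH{\hbox{\bb H}}
\def\Z{\hbox{\bb Z}}
\def\SU{{\rm SU}}
\def\SO{{\rm SO}}
\def\U{{\rm U}}
\def\Pin{{\rm Pin}}
\def\e{\epsilon}

\centerline{\bf Positive Ricci curvature on stabilised $G$-manifolds}
\centerline{\bf and the possible numbers of isolated singular orbits}
\bigskip\bigskip
\itemitem{} {\bf Abstract:} {\it We determine, in every cohomogeneity, which numbers of isolated singular orbits are compatible with an invariant metric of positive Ricci curvature. This rests on a general existence theorem: a closed simply-connected $G$-manifold has an invariant Ricci positive metric after multiplication by a sphere of large dimension, provided the cohomogeneity is not four and the exceptional orbits form a set of codimension at least three. We show that finiteness of the fundamental group does not suffice.}
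\footnote{}{2020 {\it Mathematics Subject Classification:} 53C20, 53C21, 57S15.}
\footnote{}{{\it Keywords:} $G$-manifold, singular orbit, positive Ricci curvature, Bakry-\'Emery tensor.}
\bigskip\bigskip
\centerline{\bf \S1 Introduction}
\bigskip\bigskip

Throughout this paper $G$ is a compact connected Lie group acting smoothly on a manifold $M,$ which is closed and connected. A non-principal orbit is called exceptional if it has the dimension of a principal orbit, and singular otherwise. The cohomogeneity is the dimension of $G\backslash M.$ We ask which orbit structures are compatible with an invariant metric of positive Ricci curvature.

Let us say that $M$ has {\it type $(c,p)$} if its cohomogeneity is $c\ge 2$ and it has exactly $p\ge 1$ non-principal orbits, all of them singular. Deleting open invariant tubes around these orbits leaves a bundle $M^0$ of principal orbits $G/K$ over a compact $c$-manifold $B$ with $p$ boundary components. The possible boundaries were found by Bechtluft-Sachs and Wraith. We write $\Pin(2)$ for the normaliser of $\U(1)$ in $\SU(2).$

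\proclaim Proposition 1.1. ([BW1; \S2]). Each component of $\partial B$ is a quotient $S^r/L,$ where $L$ is $\U(1),$ $\Pin(2)$ or $\SU(2)$ acting by complex or quaternionic scalars. It is thus of the form $\C P^k,$ $\C P^{2k+1}/\Z_2$ or $\HH P^k,$ and $c$ is odd. Over this component, the principal $N_G(K)/K$-bundle underlying $M^0$ is associated to $S^r\to S^r/L$ by an injective homomorphism $\alpha:L\to N_G(K)/K.$
\par

In cohomogeneity one, the existence problem was solved by Grove and Ziller.

\proclaim Theorem 1.2. ([GZ]). In cohomogeneity one, finiteness of $\pi_1(M)$ is necessary and sufficient for the existence of an invariant Ricci positive metric.
\par

In higher cohomogeneity, the general existence theorems of [BW2] and of Searle and Wilhelm [SW] assume that the orbit space already has positive Ricci curvature. By refining Perelman's metrics on punctured spheres [P], Wraith was able to apply [BW2] with many singular orbits.

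\proclaim Theorem 1.3. ([Wr; Theorem 1.8]). For every $p\ge1,$ the types $(3,p)$ and $(5,2p)$ are realised by Ricci positive $\SU(3)$-manifolds with trivial principal isotropy.
\par

It is asked in [Wr] whether more than two non-principal orbits can occur in any other cohomogeneity. Our main result is a stable form of Theorem 1.2, with no curvature hypothesis, which reduces such questions to topology. Note that the $(G\times\SO(N+1))$-manifold $M\times S^N$ has the same orbit space as $M,$ with the same principal, exceptional and singular points.

\proclaim Theorem 1.4. Let $M$ be a simply-connected $G$-manifold of cohomogeneity different from four, whose exceptional orbits (if any) form a set of codimension at least three. Then for all sufficiently large $N,$ the manifold $M\times S^N$ has a $(G\times\SO(N+1))$-invariant metric of positive Ricci curvature.
\par

There is no restriction here on the singular orbits, which need not be isolated. By Proposition 1.1, the theorem covers {\it every} simply-connected manifold of type $(c,p).$ With $G$ trivial, it says that every closed simply-connected manifold of dimension other than four admits positive Ricci curvature after multiplication by a large sphere. Spin manifolds with non-zero $\hat A$-genus show that the sphere cannot be omitted.

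For isolated singular orbits we obtain a complete list.

\proclaim Theorem 1.5. There is a manifold of type $(c,p),$ for some $G,$ with an invariant Ricci positive metric if and only if $c$ is odd and, in case $c\equiv1$ mod $8,$ $p$ is even. There is a simply-connected one if and only if $c\equiv 3$ mod $4,$ or $c\equiv1$ mod $4$ and $p$ is even, or $c=5$ and $p\ge2.$
\par

The group in Theorem 1.5 depends on $c$ and $p.$ If we keep to the setting of Theorem 1.3, the list is as follows.

\proclaim Theorem 1.6. There is an $\SU(3)$-manifold of type $(c,p)$ with trivial principal isotropy and an invariant Ricci positive metric if and only if $c\equiv3$ mod $4,$ or $c\equiv1$ mod $4$ and $p$ is even.
\par

The restrictions in both theorems are purely topological. Together with Remark 4.3, Theorem 1.6 answers the question in [Wr] affirmatively in every cohomogeneity $c\ge2.$
\medskip

We work with {\it weighted metrics}, that is, pairs $(g,f)$ of a metric and a smooth function, and with the Bakry-\'Emery tensor $\Ric_f=\Ric+\Hess f.$ In view of Theorem 1.2, one might expect Theorem 1.4 to hold whenever $\pi_1(M)$ is finite. This is false.

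\proclaim Theorem 1.7. There is a constant $D(n)$ with the following property. If a closed $n$-manifold has a weighted metric with $\Ric_f\ge0,$ then each non-trivial finite quotient of its fundamental group has a non-trivial complex representation of dimension less than $D(n).$ Consequently, in each cohomogeneity $c\ge4$ there is a free $\SU(2)$-manifold $M$ with finite fundamental group such that no $M\times S^N$ has an $\SO(N+1)$-invariant Ricci positive metric.
\par

For a fixed $N,$ restrictions of this kind follow from the work of Kapovitch and Wilking [KW]. The point of Theorem 1.7 is that the bound does not depend on $N.$
\medskip

Theorem 1.4 is obtained from the two propositions below. Second fundamental forms of boundaries are taken with respect to the outward normal, so that a Euclidean ball has positive principal curvatures. `Convex' means that the principal curvatures are non-negative.

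\proclaim Definition 1.8. A compact $G$-manifold is admissible if it has an invariant weighted metric with $\Ric_f>0$ for which the (possibly empty) boundary is convex. If no action is mentioned, $G$ is trivial.
\par

It is essential that no boundary condition is imposed on $f.$

\proclaim Proposition 1.9. Let $C$ be a compact $G$-manifold with an invariant Ricci positive metric for which $Y=\partial C$ is non-empty, totally geodesic and intrinsically Ricci positive. Let $G$ act trivially on $D^m,$ $m\ge0.$ If $W$ is admissible and of dimension $\dim C+m,$ then so is the result of attaching $C\times D^m$ to $W$ along any equivariant embedding $Y\times D^m\to\partial W.$
\par

Taking $C$ to be a hemisphere, we see that arbitrary handles of index at least three preserve admissibility. From Proposition 1.9 we will deduce

\proclaim Proposition 1.10. Every $G$-manifold satisfying the hypotheses of Theorem 1.4 is admissible.
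\par

\noindent{\bf Proof of Theorem 1.4.} Take $(g,f)$ from Proposition 1.10. As in [Lo], give $M\times S^N$ the invariant metric $g+\e^2e^{-2f/N}ds_N^2.$ Its Ricci tensor is $\Ric_f-df^2/N$ on $TM,$ which is positive for large $N.$ The mixed terms vanish. On unit vectors tangent to $S^N$ it equals $(N-1)\e^{-2}e^{2f/N}$ plus a term independent of $\e,$ and this is positive for small $\e.$ \qed

The closest earlier results are the following. Reiser and Tripaldi [RT] proved weighted theorems for connected sums and for surgery on round totally geodesic spheres. They obtained $\Ric_f>0$ on all simply-connected spin 5-manifolds and on certain highly connected manifolds. Li [Li] obtained $\Ric_f>0$ on all homotopy spheres of dimension at least seven, using an expanding cylinder with a steep weight followed by a long cap. These two ideas reappear in Lemmas 2.2 and 2.3. The new step in Proposition 1.9 is to close off only part of the boundary while keeping the rest convex. For this we use a $\cosh$-warped product over hyperbolic space, called a hyperbolic extension in [O]. (Hyperbolic ends are used to attach 1-handles in negative curvature in [WZ].) Our use of equivariant Morse theory follows Hanke's work on scalar curvature [H].

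Proposition 1.9 is proved in \S2, Proposition 1.10 in \S3, Theorems 1.5 and 1.6 in \S4, and Theorem 1.7 in \S5. We have not been able to settle the following.

\proclaim Open questions. Does Theorem 1.4 hold in cohomogeneity four, or when exceptional orbits occur in codimension two? Can $N$ be bounded in terms of $\dim M$?
\par
\bigskip\bigskip

\centerline{\bf \S2 Metrics on handles}
\bigskip\bigskip

The proof of Proposition 1.9 has three steps. We first put the boundary of $W$ into a standard form, at the price of a very steep weight. We then construct a metric on $C$ which accepts such a weight, with a curvature bound independent of the steepness. Finally we join the two pieces inside a convex hypersurface.

The boundary of an admissible manifold may be assumed strictly convex. Indeed, we can replace $g$ by $e^{2\e\phi}g,$ where $\phi$ is invariant with positive outward derivative and $\e$ is small. We also need a standard interpolation (compare [GY]).

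\proclaim Lemma 2.1. Suppose that $(g_0,f_0)$ and $(g_1,f_1)$ agree to first order along a closed submanifold $Z,$ and that near $Z$ both satisfy $\Ric+w\Hess f>mg,$ for a given $m$ and all $w$ in a compact set. Then $(g_0,f_0)$ can be altered in an arbitrarily small neighbourhood of $Z$ so as to equal $(g_1,f_1)$ near $Z,$ preserving these inequalities and any common symmetries which preserve $Z.$ In particular, a $C^1$-join along a hypersurface can be smoothed.
\par

\pf Let $r$ be the distance from $Z.$ For $\delta>0,$ choose a cut-off function $\chi(r)$ equal to 1 near $r=0$ and to 0 for $r\ge\delta,$ with $|r\chi'|,|r^2\chi''|<\delta.$ (A slowly varying function of $\log r$ will do.) Consider $(1-\chi)(g_0,f_0)+\chi(g_1,f_1).$ Its 1-jet is within $O(\delta)$ of those of both pairs. Its second derivatives are within $O(\delta)$ of the corresponding convex combination of theirs. Since $\Ric+w\Hess f$ is affine in the second derivatives, the inequalities hold for small $\delta.$ \qed

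\proclaim Lemma 2.2. Let $W$ be admissible, let $h$ be any invariant metric on $X=\partial W,$ and let $t_1>0.$ For all large $A,$ the manifold $W\cup(X\times[0,t_1])$ has an invariant weighted metric with $\Ric_f>0$ which on $X\times[0,t_1]$ is given by $$g=dt^2+e^{2t}h,\qquad f=Ae^t.$$
\par

\pf By strict convexity, on a normal collar $-3t_0\le t\le0$ of $X$ we can write $g=dt^2+g_t$ with $g_t'>0.$ Scaling $g$ does not change the tensor $\Ric_f,$ so we may assume $g_t\le e^{2t}h$ on this collar. Let $\chi(t)$ be non-decreasing, equal to 0 for $t\le-t_0$ and to 1 near $[0,t_1].$ Replace $g_t$ by $(1-\chi)g_t+\chi e^{2t}h.$ This family still has positive derivative.

Choose a smooth function $\phi(t)$ which is constant for $t\le-2t_0,$ has $\phi',\phi''>0$ for $t>-2t_0,$ and equals $e^t$ for $t\ge0.$ Then $\Hess\phi=\phi''dt^2+{1\over2}\phi'g_t'$ is non-negative everywhere, and positive definite on the compact region $-t_0\le t\le t_1.$ The metric is unchanged outside this region. Hence the weight $(1-\chi)f+A\phi$ has the required properties for all large $A.$ \qed

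Consider next a metric $d\tau^2+a(\tau)^2g_Y,$ where $\dim Y=d$ and $\Ric_Y\ge2\kappa g_Y,$ and a function $F(\tau).$ The tensor $\Ric+w\Hess F$ has no mixed terms. Its value on $\partial_\tau$ is $$-d\,{a''\over a}+wF'',\eqno{(1)}$$ and its value on unit vectors tangent to $Y$ is at least $${2\kappa-(d-1)a'^2\over a^2}-{a''\over a}+wF'{a'\over a}.\eqno{(2)}$$

\proclaim Lemma 2.3. Let $C$ be as in Proposition 1.9, with boundary metric $g_Y,$ and let $m\ge0,$ $\Lambda\ge1.$ There exists $\e>0$ such that, for all large $A,$ there is an invariant weighted metric $(g_C,F)$ on $C$ satisfying
\item{(i)} $g_C=d\tau^2+\e^2e^{2\tau}g_Y$ and $F=Ae^\tau$ on a collar $0\le\tau\le1$ of the boundary $\tau=0;$
\item{(ii)} $F\ge A,$ and $\Ric+w\Hess F>mg_C$ for all $w\in[1,\Lambda].$
\par

\pf Fix $\kappa>0$ with $\Ric_Y\ge2\kappa g_Y.$ By Lemma 2.1, we may assume that the given Ricci positive metric $g_0$ on $C$ is $dr^2+\cos^2r\,g_Y$ on a collar $0\le r\le r_0$ of the boundary. We construct $a$ and $F$ so that (1) and (2) exceed $m.$

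Fix a smooth non-decreasing function $a_1$ on $[0,3]$ which is $e^\tau$ on $[0,1]$ and constant on $[2,3].$ Put $a=\e a_1$ and $a_0=a(3).$ Choose $\e$ so small that the first two terms of (2) have sum greater than $m$ on $[0,3],$ and so that $${\kappa\over x^2}-{\Lambda(1+(m+1)a_0)\over x}>m\qquad\hbox{for all }0<x\le a_0.\eqno{(3)}$$ This choice does not involve $A.$

For $A\ge m+1,$ choose $F$ on $[0,\infty)$ with $F=Ae^\tau$ on $[0,2],$ with $F''\ge m+1$ everywhere, and with $F''=m+1$ on $[3,\infty).$ On $[0,3]$ the last term of (2) is non-negative, and (1) exceeds $m$ once $A$ is large.

Now choose $r_1\in(0,r_0)$ so small that $\sigma=\sin r_1$ satisfies $$\sigma<a_0,\qquad(d-1)\sigma^2\le\kappa,\qquad\sigma F'(4)\le1.$$ Continue $a$ smoothly beyond $\tau=3$ as a concave function with $a'=-\sigma$ for $\tau\ge4.$ It reaches zero at some $\tau_*\in(4,4+a_0/\sigma].$ On $[3,\tau_*)$ we therefore have $|a'|F'\le1+(m+1)a_0,$ so (2) exceeds $m$ by (3). The expression (1) is at least $m+1$ there.

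For small $\delta>0,$ stop at the time $T<\tau_*$ when $a(T)=\delta\cos r_1.$ Attach $C-\{r<r_1\}$ with the metric $\delta^2g_0,$ setting $\tau=T+\delta(r-r_1)$ on its collar. There $a=\delta\cos r$ and $a'=-\sin r,$ so the join is $C^1.$ On this collar replace $F'$ by $\chi(r)F',$ where $\chi$ is a fixed cut-off function equal to 1 near $r_1$ and to 0 near $r_0.$ Extend $F$ as a constant over the rest of $C.$

As $\delta\to0,$ the eigenvalues of $\Hess F$ on the attached piece are $O(\delta^{-1}),$ whereas those of $\Ric$ are at least a positive multiple of $\delta^{-2}.$ So (ii) holds for small $\delta.$ Lemma 2.1 smooths the join without changing $F.$ \qed

\noindent{\bf Proof of Proposition 1.9.} If $m=0,$ the metrics of Lemmas 2.2 and 2.3 fit together along $t=\tau=0,$ provided we take $h=\e^2g_Y$ on $Y.$ Any remaining boundary components are convex. So assume $m\ge1,$ and put $n=\dim W.$

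We make our choices in the following order. Fix a smooth radial function $\psi:\R^m\to[0,1]$ with $\psi(z)=|z|^2$ for $|z|\le1/2,$ $\psi>1/4$ for $|z|>1/2,$ and $\psi=1$ for $|z|\ge3/4.$ Choose $R\ge1$ with $|\Hess\psi|\le R^2,$ and set $\Lambda=\sqrt{1+R^2}.$ Take $\e$ from Lemma 2.3. Parametrise the attaching region as $Y\times\{|z|\le R\},$ and choose an invariant metric $h$ on $X=\partial W$ which equals $\e^2g_Y+|dz|^2$ there. Finally take $A>n-1$ large enough for Lemma 2.3, and for Lemma 2.2 with $t_1=\log(2\Lambda).$

Extend the formulas of Lemma 2.2 to all $t\ge0,$ and put $y=e^{-t}.$ They become $$g={dy^2+h\over y^2},\qquad f={A\over y},\qquad 0<y\le1.$$ Define $\eta\ge0$ on $X$ by $\eta^2=\psi(z/R)$ on the attaching region and $\eta=1$ elsewhere. Let $$\Omega=W\cup\{(x,y)\in X\times(0,1]\ |\ y\ge\eta(x)\}.$$

We claim that $\partial\Omega$ is convex. It is the zero set of $\Phi=(\eta^2-y^2)/2,$ which increases outwards. By the formula for a conformal change, its second fundamental form is a positive multiple of the restriction of $$\Hess\Phi-y^{-1}(\partial_y\Phi)(dy^2+h)={\textstyle{1\over2}}\Hess_h(\eta^2)+h,$$ where the Hessian on the left is that of $dy^2+h.$ The right-hand side is non-negative by the choice of $R.$

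The domain $\Omega$ has a non-compact end at $y=0,$ $z=0.$ Near it, introduce coordinates $$y={e^{-\tau}\over\cosh s},\qquad z=e^{-\tau}\tanh s\cdot\theta,\qquad\theta\in S^{m-1}.$$ Regard $(s,\theta)$ as polar coordinates on the $m$-dimensional hyperbolic space $({\cal H},g_{\cal H}),$ and write $w=\cosh s.$ Substitution gives $$g=g_{\cal H}+w^2(d\tau^2+\e^2e^{2\tau}g_Y),\qquad f=w\cdot Ae^\tau.$$ In the region $\tau\ge\log2,$ that is $y^2+|z|^2\le1/4,$ we have $\eta=|z|/R.$ The condition $y\ge\eta$ then reads $w\le\Lambda.$ So this part of $\Omega$ is $([\log2,\infty)\times Y)\times D^m,$ where $D^m=\{w\le\Lambda\}\subset{\cal H}.$ The rest of $\Omega-W$ has $y\ge1/(2\Lambda),$ so $\Ric_f>0$ there by Lemma 2.2.

Replace the part $\tau\ge\log2$ by $(C-\{\tau<\log2\})\times D^m,$ with $$g=g_{\cal H}+w^2g_C,\qquad f=wF.$$ By Lemma 2.3(i) nothing has changed for $\tau\le1,$ so the result is smooth and invariant. The part of $\Omega$ which we have kept is $W$ together with a collar of variable width. The new piece is attached to it along a concentric copy of $Y\times D^m.$ Thus we have constructed the required $G$-manifold, with its corners rounded. The new boundary piece $w=\Lambda$ has principal curvatures $\coth s$ and $\tanh s,$ so it is convex.

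It remains to compute $\Ric_f$ on the new piece. Put $k=\dim C.$ On ${\cal H}$ we have $\Hess w=wg_{\cal H}$ and $|dw|^2=w^2-1.$ The warped product formulas ([B; 9.106]) give $$\eqalign{\Ric&=-(n-1)g_{\cal H}+\Ric_C-\bigl(mw^2+(k-1)(w^2-1)\bigr)g_C,\cr \Hess(wF)&=wFg_{\cal H}+w\Hess_CF+wF(w^2-1)g_C.\cr}$$ The Hessian has no mixed term: for $U$ tangent to ${\cal H}$ and $V$ tangent to $C,$ that term is $UV(wF)-w^{-1}U(w)V(wF)=0.$ Adding, we obtain $$\Ric_f=(wF-n+1)\bigl(g_{\cal H}+(w^2-1)g_C\bigr)+\bigl(\Ric_C+w\Hess_CF-mg_C\bigr).$$ This is positive definite, by Lemma 2.3(ii) and the inequality $wF\ge A>n-1.$ \qed

Handles of index two need a different treatment, for which we use the next lemma. A similar neck underlies the connected sum theorem of [RT].

\proclaim Lemma 2.4. A closed Ricci positive manifold of dimension $n\ge3,$ with the interiors of finitely many disjoint discs removed, is admissible.
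\par

\pf By Lemma 2.1, we may assume that the metric $g$ has constant curvature 1 near the centres of the discs. Let $\zeta\ge0$ be smooth away from the centres, and near each centre let it be a function of the distance $r$ with $\zeta_r=-\sin^{1-n}r.$ Then $\zeta$ is harmonic near the centres, so $\Delta\zeta$ is bounded. Set $u=1+\e\zeta=e^{(n-2)\phi}.$ By the conformal change formulas, the Bakry-\'Emery tensor of the weighted metric $(e^{2\phi}g,\ f=\log u)$ is $$\Ric_g-(n-2)d\phi^2-(\Delta\phi)g\ \ge\ \Ric_g-{\Delta u\over(n-2)u}\,g.$$ Fix $\e>0$ so small that this is positive.

Near a centre the new metric is $d\tau^2+a^2ds^2_{n-1},$ where $d\tau=-e^\phi dr$ and $a=e^\phi\sin r.$ As $r\to0$ we have $u\sim\e r^{2-n}/(n-2)$ and $-ru_r/u\to n-2.$ Hence $a$ tends to some $a_\infty>0,$ $a'\to0,$ and $f'$ remains bounded.

Cut the end at a large value $\tau_1.$ If $a'(\tau_1)\ge0,$ the boundary is convex. Otherwise continue $a$ and $f$ in a $C^1$ fashion with $a''=1/(2a_\infty)$ and $f''=n/(2a_\infty^2),$ until $a'=0.$ The length of the added interval tends to zero as $\tau_1\to\infty.$ On it, (1) and (2) with $w=1$ and $2\kappa=n-2$ tend to $1/(2a_\infty^2)$ and $(n-5/2)/a_\infty^2$ respectively. Both are positive, and Lemma 2.1 smooths the join. \qed
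\bigskip

\centerline{\bf \S3 Metrics on simply-connected $G$-manifolds}
\bigskip\bigskip

We prove Proposition 1.10 first for the trivial group, then for semisimple groups, and then in general. We will use Wall's theorem [Wa; Theorem 3]: if $Z$ is a compact connected cobordism of dimension $n$ and $(Z,\partial_-Z)$ is $r$-connected with $r\le n-4,$ then $Z$ is built from a collar on $\partial_-Z$ using handles of index greater than $r.$

\proclaim Lemma 3.1. If $W$ is admissible, then so is $W\times D^m$ with its corners rounded.
\par

\pf Assume $\partial W$ strictly convex. A suitable function of the distance to $\partial W$ gives a convex function $\rho\ge0$ on $W$ which vanishes outside a collar, increases outwards, and equals 1 on $\partial W.$ Take the convex domain $\{\rho+|z|^2\le1/2\}\subset W\times\R^m,$ with the product metric and the weight $f+|z|^2.$ \qed

\proclaim Proposition 3.2. Every compact simply-connected manifold $B$ of dimension $c\ne4,$ with or without boundary, is admissible.
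\par

\pf For $c\le2$ the manifold is a disc or $S^2,$ and we use the flat metric with weight $|z|^2$ or the round metric. For $c=3$ it is $S^3$ less a number of discs, by the Poincar\'e conjecture, and Lemma 2.4 applies.

Let $c\ge5.$ By Wall's theorem, $B$ has a handle decomposition with one 0-handle and no 1-handles. Links in $S^{c-1}$ are trivial, and each component has two framings. So the union $B_2$ of the handles of index at most two is determined by the numbers of twisted and untwisted 2-handles. If one of them is twisted, we make all of them twisted by handle slides. If none is, we make their number even, adding a cancelling pair of 2- and 3-handles if necessary.

It follows that $B_2\cong(X-{\rm int}\,D^4)\times D^{c-4},$ where $X$ is $S^4,$ a connected sum of copies of $\C P^2,$ or a connected sum of copies of $S^2\times S^2.$ These manifolds have Ricci positive metrics by [P] and [SY]. Thus $B_2$ is admissible by Lemmas 2.4 and 3.1. Proposition 1.9 deals with the remaining handles. \qed

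Next we collect three facts about bundles. The first is standard, the second is a weighted version of the argument in [GPT], and the third is a case of Lott's theorem [Lo; Theorem 2].

\proclaim Lemma 3.3. Let $E\to B$ be a fibre bundle of compact manifolds.
\item{(a)} Suppose that the fibre is closed and has a Ricci positive metric invariant under a compact structure group. If $B$ is admissible, then so is $E,$ by means of a connection metric with small fibres and the pulled back weight. If $B$ is closed, any connection can be used.
\item{(b)} Suppose that $B$ is closed and $E$ is a principal circle bundle with non-zero real Euler class. Let a compact group $L$ act on $E,$ commuting with the circle. If $B$ is admissible for $L,$ then $E$ is admissible for $L\times\U(1).$
\item{(c)} Suppose that $E$ is closed with $\Ric_f>0,$ and that the fibres are the orbits, all principal, of a compact group preserving $(g,f).$ Then $\Ric_{\bar f}>0$ for the quotient metric on $B,$ where $e^{-\bar f}$ is the fibre integral of $e^{-f}.$
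\par

\noindent{\bf Proof of (a) and (b).} (a) Scale lengths in the fibres by $\e.$ By [B; 9.70], on unit vectors the Ricci tensor has horizontal block $\Ric_B+O(\e^2),$ mixed block $O(\e),$ and vertical block at least a positive multiple of $\e^{-2}.$ The corresponding blocks of the Hessian are $\Hess_Bf,$ $O(\e)$ and 0. So $\Ric_f>0$ for small $\e.$ If the connection over a normal collar is pulled back from $\partial B,$ then the second fundamental form of $\partial E$ is the pull-back of that of $\partial B.$

(b) Let $\delta_f=e^f\delta e^{-f}$ and $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle.$ By weighted Hodge theory, the curvature class has a unique representative $\omega\ne0$ with $\delta_f\omega=0.$ By uniqueness it is $L$-invariant. Choose a connection form $\theta$ with $d\theta=\omega,$ and make it invariant by averaging. Let $b>0$ be the mean of $|\omega|^2/2$ with respect to $e^{-f}d{\rm vol},$ and let $\phi$ be an invariant solution of $\Delta_f\phi=|\omega|^2/2-b.$

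Give $E$ the metric $g+v^2\theta^2$ with $v=\e e^{\e^2\phi},$ and the pulled back weight. For unit vectors $X$ horizontal and $U$ vertical, the submersion formulas give $$\eqalign{\Ric^E_f(X,X)&=\Ric^B_f(X,X)-v^{-1}\Hess v(X,X)-{\textstyle{1\over2}}v^2|\iota_X\omega|^2=\Ric^B_f(X,X)+O(\e^2),\cr \Ric^E_f(U,U)&=-v^{-1}\Delta_fv+{\textstyle{1\over2}}v^2|\omega|^2=b\e^2+O(\e^4),\cr |\Ric^E_f(X,U)|&={\textstyle{1\over2}}v^{-2}|\delta_f(v^3\omega)(X)|=O(\e^3).\cr}$$ This form is positive definite for small $\e.$ \qed

\proclaim Lemma 3.4. Let $G$ be semisimple, $H\subset G$ a closed subgroup and $V$ an orthogonal representation of $H.$ Suppose that $\dim V\ge3,$ or that $\dim V=2$ and $H$ is transitive on the unit circle. Then $C=G\times_HD(V)$ satisfies the hypotheses of Proposition 1.9.
\par

\pf Give $G$ a bi-invariant metric, and write its Lie algebra as an orthogonal sum ${\bf h}\oplus{\bf m},$ where ${\bf h}$ is the Lie algebra of $H.$ If $x\in{\bf m}$ and $[x,{\bf m}]=0,$ then $[x,{\bf h}]$ is orthogonal to both ${\bf h}$ and ${\bf m}.$ So $x$ is central, and hence zero. In particular, normal homogeneous quotients of $G$ are Ricci positive.

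Let $H$ act isometrically on a round sphere $S$ of dimension at least two. We claim that the quotient metric on $G\times_HS$ is Ricci positive. By O'Neill's formula its sectional curvature is non-negative, and it suffices to place each non-zero horizontal vector $(x,v)$ of $G\times S$ in a positively curved horizontal plane. If $v\ne0,$ this is possible because the horizontal space projects onto the tangent space of $S.$ If $v=0,$ then $x\in{\bf m},$ and we pair it with $(x',0),$ where $x'\in{\bf m}$ and $[x,x']\ne0.$

Take $S$ to be the sphere of radius $R$ in $V\oplus\R.$ Then $C$ is half of $G\times_HS.$ Its boundary $Y$ is the fixed set of an isometric reflection, and so is totally geodesic. If $\dim V\ge3,$ the claim also applies to $Y.$ If $\dim V=2,$ then $Y$ is a single orbit whose metric tends to the normal homogeneous one as $R\to\infty.$ It is therefore Ricci positive for large $R.$ \qed

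\noindent{\bf Proof of Proposition 1.10.} Suppose first that $G$ is semisimple. By Mayer's theorem ([M; Satz 2.2], see also [H; \S3]), $M$ has an invariant Morse function such that, at each critical orbit, the isotropy group acts trivially on the negative space of the Hessian. The negative of this function decomposes $M$ into handles $$(G\times_HD(V))\times D^m,$$ with trivial action on $D^m.$

Call such a handle principal if $G/H$ is a principal orbit. In that case it consists entirely of principal orbits. Its attaching region therefore misses the belt $G/H'\times S^{m'-1}$ of any non-principal handle, and can be pushed off that handle by a radial equivariant isotopy. So we may attach the principal handles first. Their union $M^0$ is a bundle of principal orbits over a compact manifold $B$ with $\dim B\ne4.$

Consider a non-principal handle. If $H$ acts on $V$ through a finite group, then $G/H\times D^m$ consists of exceptional orbits, and $\dim V\ge3$ by hypothesis. Otherwise $\dim V\ge2,$ and in the case of equality $H$ is transitive on the unit circle. So Lemma 3.4 applies to every non-principal handle.

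We claim that $B$ is simply-connected. Let $M^0=Z_0\subset Z_1\subset\cdots\subset Z_l=M$ be the stages at which the non-principal handles are added. Their attaching regions are connected and non-empty, so every $Z_i$ is connected. Let $\Pi_i$ be the quotient of $\pi_1(Z_i)$ by the normal subgroup generated by the loops in a principal orbit. This does not depend on the orbit, since the union of the principal orbits of $Z_i$ is connected. A handle with $\dim V\ge3$ does not change the fundamental group. A handle with $\dim V=2$ only kills a loop in the principal orbit $G\times_HS(V).$ Hence $\pi_1(B)=\Pi_0\cong\Pi_l=1.$

Now $B$ is admissible by Proposition 3.2, $M^0$ by Lemma 3.3(a), and $M$ by Proposition 1.9.

For general $G,$ choose an embedding $G\subset G'=\SU(k).$ The simply-connected manifold $P=G'\times M$ carries commuting free actions of $G'$ (on the left) and of $G$ (diagonally). The quotient $M'=G'\times_GM$ is a simply-connected $G'$-manifold with the same isotropy groups and slice representations as $M.$ So it is admissible by the first case.

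Let $G_s$ be the commutator subgroup of $G,$ and let $T$ be the torus $G/G_s.$ The $T$-bundle $P/G_s\to M'$ is a tower of circle bundles with simply-connected total spaces, and hence with non-zero real Euler classes. By Lemma 3.3(b), $P/G_s$ is admissible for $G'\times T.$ Apply Lemma 3.3(a) to $P\to P/G_s,$ using bi-invariant fibres and a connection invariant under $G'$ and the centre of $G.$ Since $G$ is generated by its centre and $G_s,$ this shows that $P$ is admissible for $G'\times G.$ Finally, dividing by $G'$ and using Lemma 3.3(c) gives a $G$-invariant weighted metric on $M$ with $\Ric_f>0.$ \qed
\bigskip

\centerline{\bf \S4 Numbers of singular orbits}
\bigskip\bigskip

We begin with the restrictions. Together with Proposition 1.1, the following lemma gives the `only if' parts of Theorems 1.5 and 1.6.

\proclaim Lemma 4.1. Let $M$ have type $(4k+1,p).$
\item{(i)} If $k$ is even, then $p$ is even.
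\item{(ii)} If $M$ is simply-connected, then $p\ge2,$ and $p$ is even unless $k=1.$
\item{(iii)} If $G=\SU(3)$ and the principal isotropy is trivial, then $p$ is even.
\par

\pf Each component of $\partial B$ is $\C P^{2k}$ or $\HH P^k.$ For even $k$ both have odd Euler characteristic, whereas that of $\partial B$ is even. This proves (i).

For (ii) we may assume that $k$ is odd. The singular orbits have codimension greater than two, so $M^0$ and $B$ are simply-connected. Orient $B.$ The signature of $\partial B$ vanishes, and so does that of $\HH P^k.$ Hence the copies of $\C P^{2k}$ cancel in oppositely oriented pairs. If $k\ge3,$ the Pontrjagin number $p_1^k[\HH P^k]=\pm(2k-2)^k$ is non-zero, so the copies of $\HH P^k$ also cancel in pairs.

If $k=p=1,$ then $\partial B=\HH P^1.$ A faithful unitary representation of $N_G(K)/K$ gives a vector bundle over $B$ whose restriction to $\partial B$ is associated to the Hopf bundle by a non-trivial representation of $\SU(2).$ Its second Chern number on $\partial B$ is then non-zero, which is impossible on an oriented boundary.

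For (iii), consider $c_2$ of the principal bundle $M^0\to B.$ An injection $\U(1)\to\SU(3)$ has weights $a,b,-a-b$ with $a,b$ coprime. On $\C P^{2k},$ the class $c_2$ is therefore a generator times the odd number $a^2+ab+b^2.$ An injection $\SU(2)\to\SU(3)$ is conjugate to the standard one, so on $\HH P^k$ the class $c_2$ is a generator. Thus $c_2^k$ is odd on each boundary component. Since it vanishes mod 2 on $\partial B,$ the number $p$ is even. \qed

\noindent{\bf Proof of Theorem 1.5.} By Theorem 1.4, in the simply-connected case we need only produce $G$-manifolds of the listed types. The first two families below come from [BW1].

If $c\equiv3$ mod 4, the unit sphere in $\HH^{(c+1)/4}\oplus\R^3$ is an $\SU(2)$-manifold of type $(c,1).$ For any odd $c,$ let $\U(1)$ act on $S^{c+1}\subset\C^{(c+1)/2}\oplus\R$ by scalars on the first summand. Then $\SU(2)\times_{\U(1)}S^{c+1}$ has type $(c,2).$ Fibre connected sums along principal orbits preserve simple connectivity, and give all $p$ and all even $p$ respectively.

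Let $c=5$ and $p\ge2.$ Take $G=\SU(2p-2),$ and let $B$ be $S^5$ less $p$ discs. Let $\alpha_1:\SU(2)\to G$ be the sum of $p-1$ standard representations, and let $\alpha_2,\dots,\alpha_p$ be the standard inclusion. Identify the boundary spheres with $\HH P^1,$ reversing the orientation of the first only. The second Chern numbers of the bundles $G\times_{\alpha_i}S^7$ then sum to zero, so these bundles extend to a principal bundle over $B.$ Attaching the tubes $G\times_{\alpha_i}D^8$ gives a simply-connected manifold of type $(5,p).$
\medskip

It remains to treat $c=4k+1$ with $k$ odd and $p$ arbitrary, without requiring simple connectivity. Let $j$ be the least power of two exceeding $k,$ let $G=\SU(2j),$ and let $\alpha:\SU(2)\to G$ be the sum of $j$ standard representations. The bundle $\xi=G\times_\alpha S^{4k+3}$ over $\HH P^k$ has total Chern class $(1+u)^j\equiv1$ mod 2, where $u$ generates $H^4.$

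It suffices to find a connected admissible manifold $B,$ bounded by $p$ copies of $\HH P^k,$ over which the copies of $\xi$ extend. Indeed, the total space is then admissible by Lemma 3.3(a). We attach the tubes $G\times_\alpha D^{4k+4}$ using Lemma 3.4 and Proposition 1.9, and multiply by a sphere as in the proof of Theorem 1.4.

For $k=1,$ let $B$ be $\R P^2\times S^3$ less $p$ discs. This is admissible by Lemma 2.4. Since $H^5(B,\partial B;\Z)=\Z_2,$ the even class $c_2(\xi)$ on $\partial B$ extends over $B.$ The map $c_2:B\SU(4)\to K(\Z,4)$ is 6-connected, so the bundle extends as well.

For $k\ge3,$ recall that $\HH P^k$ is a boundary when $k$ is odd (see [BW1]). As the Chern classes of $\xi$ are even, all Stiefel-Whitney numbers of the map $\HH P^k\to BG$ vanish. This map therefore bounds, by [CF; 17.2]. Take a null-bordism $B$ of $p$ copies. By surgery below the middle dimension in the interior ([K; Proposition 4]), we may assume that the map $B\to B{\rm O}\times BG,$ classifying the stable normal bundle and the $G$-bundle, is 6-connected. Here we use $c\ge13.$

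The target has $\pi_1=\pi_2=\Z_2.$ The tautological line bundle and the Hopf bundle define a map $\R P^2\times S^2\to B{\rm O}\subset B{\rm O}\times BG$ which is bijective on $\pi_1$ and surjective on $\pi_2.$ Up to homotopy, it lifts to a 2-connected embedding $\R P^2\times S^2\to B.$ A closed tubular neighbourhood $W$ of the image is admissible: by Lemma 3.3(a) it is half of a Ricci positive sphere bundle, cut along the fixed set of a reflection. The codimension is at least nine, so $(B-{\rm int}\,W,\partial W)$ is 2-connected by general position. By Wall's theorem, $B$ is obtained from $W$ by handles of index at least three. It is therefore admissible by Proposition 1.9. \qed

For Theorem 1.6 no weights are needed. Instead we exploit the symmetry of the surgery construction of Sha and Yang [SY]. We include the case we require.

\proclaim Lemma 4.2. (Compare [SY].) Let $l\ge2$ and $0<R<\pi/2.$ There is a Ricci positive metric $dt^2+h^2ds_3^2+\phi^2ds_l^2$ on $D^4\times S^l$ such that $h'>0,$ $\phi=\sin R$ and $\phi'>\cos R$ at the boundary.
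\par

\pf Put $\beta=(l-1)/3.$ Solve $\phi''=(\beta/2)\phi^{-\beta-1}$ with $\phi(0)=1,$ $\phi'(0)=0,$ and set $h=2\phi'/\beta.$ Then $\phi'^2=1-\phi^{-\beta}$ and $h'=\phi^{-\beta-1}.$ The metric is smooth at $t=0,$ since $\phi$ is even and $h$ is odd with $h'(0)=1.$ With $Q=\phi^{-\beta-2}$ we have $${\phi''\over\phi}={h'\phi'\over h\phi}={\beta Q\over2},\qquad{1-\phi'^2\over\phi^2}=Q,\qquad{1-h'^2\over h^2}\ge-{h''\over h}={\beta(\beta+1)Q\over2}.$$ The inequality is Cauchy's mean value theorem applied to $(1-\phi^{-2\beta-2})/(1-\phi^{-\beta}).$ The three Ricci eigenvalues are $$-3{h''\over h}-l{\phi''\over\phi},\quad -{h''\over h}+2{1-h'^2\over h^2}-l{h'\phi'\over h\phi},\quad -{\phi''\over\phi}+(l-1){1-\phi'^2\over\phi^2}-3{h'\phi'\over h\phi},$$ and each is at least $\beta Q>0.$ As $\phi'\to1,$ we can stop where $\phi'>\cos R$ and rescale. \qed

\noindent{\bf Proof of Theorem 1.6.} The case $c=3$ is part of Theorem 1.3, so let $c\ge5$ be odd and put $l=c-3.$ If $p$ is even, take $L=\U(1)$ and $V=\C^{l/2},$ and let $L$ act trivially on $\R^2.$ If $p$ is odd, so that $c\equiv3$ mod 4, take $L=\Pin(2)$ and $V=\HH^{l/4},$ and let $L/\U(1)$ act on $\R^2$ by a reflection. In both cases $L$ acts by scalars on $V$ and on $S^3\subset\HH.$

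Let $S^{l+1}$ be the unit sphere in $V\oplus\R^2.$ On the unit circle of $\R^2,$ choose an $L$-invariant set of $p/2$ points in the first case and of $p$ points in the second. Remove disjoint balls of a common radius $R$ about these points, and multiply by a round $S^3$ whose radius is the boundary value of $h$ in Lemma 4.2. Fill each boundary component with the manifold $S^l\times D^4$ of that lemma. At each join both warping functions have strictly concave corners. Smoothing these functions preserves positive Ricci curvature, by Perelman's gluing argument ([P; \S4]). We obtain a closed Ricci positive manifold $P$ of dimension $c+1,$ on which $L$ acts isometrically.

The action is free away from the spheres $S^l\times\{0\}.$ Each of these is the unit sphere in $V\oplus\R,$ where $\R$ is the tangent line to the circle, and only its two poles have non-trivial isotropy. In the first case we get $p$ fixed points. In the second, $L/\U(1)$ permutes the $2p$ poles freely, because it reverses the direction of the circle. In both cases there are exactly $p$ non-free orbits, each with isotropy $\U(1).$

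Embed $L\subset\SU(2)\subset\SU(3).$ Then $M=\SU(3)\times_LP$ has type $(c,p)$ and trivial principal isotropy. It is a $P$-bundle over the Ricci positive space $\SU(3)/L.$ Lemma 3.3(a), with an invariant connection and constant weight, gives an invariant Ricci positive metric. \qed

\noindent{\bf Remark 4.3.} The same construction works with $V=\C^{l/2}$ and $L=\Z_4\subset\U(1),$ where a generator reflects $\R^2.$ It gives Ricci positive $\SU(3)$-manifolds with any number of exceptional orbits in each even cohomogeneity $l+4\ge6.$ In cohomogeneities four and two, take instead $P=S^2\times S^2$ with a half-turn of both factors, and $P=S^2$ with the rotation group $\Z_2\times\Z_2.$ These give four and three exceptional orbits respectively.
\bigskip\bigskip

\centerline{\bf \S5 Finite fundamental groups}
\bigskip\bigskip

To prove Theorem 1.7, we study how quickly heat spreads between the sheets of a finite cover. The dimension limits the rate at which this can happen. A deck group without small representations would force it to happen abruptly.

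Let $\tilde M$ be a closed connected $n$-manifold with $\Ric_f\ge0,$ on which a finite group $\Gamma\ne1$ acts freely, preserving $g$ and $f.$ All integrals are taken with respect to $e^{-f}d{\rm vol}.$ The semigroup $P_t=e^{t\Delta_f}$ satisfies the local Poincar\'e inequalities ([BGL; Theorem 4.7.2]) $$2t|\nabla P_tu|^2\le P_t(u^2)-(P_tu)^2\le2tP_t|\nabla u|^2.\eqno{(4)}$$ Let $k_t(x,y)$ be its kernel, and let $\bar k_t(x,y)$ be the average of $k_t(x,\gamma y)$ over $\gamma\in\Gamma.$ Both solve the heat equation in each variable. Define the $\Gamma$-invariant functions $$E_t(x)=\int k_t\log(k_t/\bar k_t)\,dy,\qquad V_t(x)={1\over2}\int|k_t-\bar k_t|\,dy.$$ Both are non-increasing in $t,$ and integration by parts gives $$\partial_tE_t=-\int|\nabla_y\log(k_t/\bar k_t)|^2k_t\,dy.\eqno{(5)}$$

The dimension enters only through the following lemma. The Fisher information bound in its proof is familiar; compare [Ba].

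\proclaim Lemma 5.1. For $0<s<t$ we have $P_{t-s}E_s\le E_t+(n/2)\log(t/s).$
\par

\pf Fix $x$ and a unit vector $e$ at $x.$ Put $u(y)=\partial_e\log k_t(x,y)$ and $J=\int u^2k_t\,dy.$ At $x$ we have $\partial_eP_tu=J=P_t(u^2),$ so (4) gives $J\le1/(2t).$ Summing over an orthonormal basis, we get $\int|\nabla_xk_t|^2/k_t\,dy\le n/(2t).$

As $\bar k_t$ is $\Gamma$-invariant in $y,$ we have $E_t=\int(k_t\log k_t-\bar k_t\log\bar k_t)\,dy.$ Hence $$(\partial_t-\Delta_f)E_t=\int\Bigl({|\nabla_x\bar k_t|^2\over\bar k_t}-{|\nabla_xk_t|^2\over k_t}\Bigr)dy\ge-{n\over2t}.$$ The lemma follows from the maximum principle. \qed

The next lemma adapts an argument of Salez [S].

\proclaim Lemma 5.2. If $V_T(x)\le1/4,$ then $E_{eT}(x)\le5.$
\par

\pf Let $t\ge T,$ and work with the probability measure $k_t(x,y)\,dy.$ The set where $k_t>2\bar k_t$ has probability at most $2V_t(x)\le1/2.$ So $\log(k_t/\bar k_t)\le\log2$ with probability at least $1/2.$ As long as $z(t)=E_t(x)-\log2$ is positive, the variance of $\log(k_t/\bar k_t)$ is therefore at least $z^2/2.$ By (4) and (5), this variance is at most $-2tz'.$ Thus $(1/z)'\ge1/(4t),$ and integrating over $[T,eT]$ gives $z(eT)\le4.$ \qed

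\proclaim Lemma 5.3. Suppose that every non-trivial irreducible complex representation of $\Gamma$ has dimension at least $D.$ If $E_s(y)\le b$ and $P_sE_s(y)\le b,$ then for every $\lambda>1$ we have $$2V_{2s}(y)\le{\lambda\over\sqrt D}+{4(b+1)\over\log\lambda}.$$
\par

\pf Use the uniform probability measure on $\Gamma$ to define means $\langle u\rangle,$ norms and convolutions. Plancherel's formula gives Gowers' mixing inequality [G]: $$\|u*v-\langle u\rangle\langle v\rangle\|_2\le D^{-1/2}\|u\|_2\|v\|_2.$$ For a probability density $q$ on $\Gamma,$ write $\Ent q=\langle q\log q\rangle.$ The part of $q$ where $q>\lambda$ has mass at most $(\Ent q+1)/\log\lambda.$ The remaining part has squared $L^2$-norm at most $\lambda.$ Applying the mixing inequality to the remaining parts of two densities gives $$\|q*q'-1\|_1\le{\lambda\over\sqrt D}+{2(\Ent q+\Ent q'+2)\over\log\lambda}.\eqno{(6)}$$

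Let $\Omega$ be a fundamental domain for $\Gamma.$ Put $\kappa(x,z)=|\Gamma|\bar k_s(x,z)$ and $q_{xz}(\gamma)=k_s(x,\gamma z)/\bar k_s(x,z).$ These are probability densities in $z\in\Omega$ and in $\gamma\in\Gamma$ respectively, and $E_s(x)=\int_\Omega\kappa(x,z)\Ent q_{xz}\,dz.$ The semigroup law gives $$k_{2s}(y,\gamma w)-\bar k_{2s}(y,w)={1\over|\Gamma|}\int_\Omega\kappa(y,z)\kappa(z,w)\bigl((q_{yz}*q_{zw})(\gamma)-1\bigr)\,dz.$$ Thus $2V_{2s}(y)$ is at most the mean of $\|q_{yz}*q_{zw}-1\|_1$ for the probability measure $\kappa(y,z)\kappa(z,w)\,dz\,dw$ on $\Omega\times\Omega.$ For this measure, the means of $\Ent q_{yz}$ and $\Ent q_{zw}$ are $E_s(y)$ and $P_sE_s(y).$ Now apply (6). \qed

\noindent{\bf Proof of Theorem 1.7.} Put $b=2n+5,$ $\lambda=e^{16(b+1)}$ and $D(n)=16\lambda^2.$ Suppose that $\Gamma\ne1$ is a finite quotient of the fundamental group with no non-trivial representation of dimension less than $D(n).$ Let $\tilde M$ be the corresponding cover.

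Uniformly in $x,$ we have $V_t(x)\to1-1/|\Gamma|\ge1/2$ as $t\to0,$ and $V_t(x)\to0$ as $t\to\infty.$ So there is a least $T>0$ such that $V_T(x)\le1/4$ for some $x.$ Set $s=T/4.$ By Lemmas 5.1 and 5.2, $P_{eT-s}E_s(x)\le5+(n/2)\log(4e).$ Hence some point $y$ has $E_s(y)\le5+(n/2)\log(4e)\le b.$ Using Lemma 5.1 again, together with $E_{2s}\le E_s,$ we find $$P_sE_s(y)\le5+(n/2)\log(8e)\le b.$$ Lemma 5.3 now gives $V_{T/2}(y)\le1/4,$ contradicting the choice of $T.$

For the last assertion, let $\Gamma$ be the alternating group on $k>D(c+3)+1$ letters. Its non-trivial representations have dimension at least $k-1.$ As $c\ge4,$ there is a closed $c$-manifold $B$ with fundamental group $\Gamma.$ Put $M=B\times\SU(2).$ By Lemma 3.3(c), an $\SO(N+1)$-invariant Ricci positive metric on $M\times S^N$ would give $\Ric_f>0$ on $M,$ which we have just excluded. \qed
\bigskip

\centerline{\bf References}
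\bigskip
{\parindent=38pt
\item{[B]} A. L. Besse, {\it Einstein Manifolds}, Springer-Verlag, Berlin (1987).
\medskip
\item{[Ba]} R. H. Bamler, {\it Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\medskip
\item{[BGL]} D. Bakry, I. Gentil, M. Ledoux, {\it Analysis and Geometry of Markov Diffusion Operators}, Springer (2014).
\medskip
\item{[BW1]} S. Bechtluft-Sachs, D. J. Wraith, {\it On the topology of $G$-manifolds with finitely many non-principal orbits}, Topol. Appl. {\bf 159} (2012), 3282-3293.
\medskip
\item{[BW2]} S. Bechtluft-Sachs, D. J. Wraith, {\it On the curvature of $G$-manifolds with finitely many non-principal orbits}, Geom. Dedicata {\bf 162} (2013), 109-128.
\medskip
\item{[CF]} P. E. Conner, E. E. Floyd, {\it Differentiable Periodic Maps}, Springer-Verlag (1964).
\medskip
\item{[G]} W. T. Gowers, {\it Quasirandom groups}, Combin. Probab. Comput. {\bf 17} (2008), 363-387.
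\medskip
\item{[GPT]} P. B. Gilkey, J. H. Park, W. Tuschmann, {\it Invariant metrics of positive Ricci curvature on principal bundles}, Math. Z. {\bf 227} (1998), 455-463.
\medskip
\item{[GY]} L. Z. Gao, S.-T. Yau, {\it The existence of negatively Ricci curved metrics on three manifolds}, Invent. Math. {\bf 85} (1986), 637-652.
\medskip
\item{[GZ]} K. Grove, W. Ziller, {\it Cohomogeneity one manifolds with positive Ricci curvature}, Invent. Math. {\bf 149} (2002), 619-646.
\medskip
\item{[H]} B. Hanke, {\it Positive scalar curvature with symmetry}, J. Reine Angew. Math. {\bf 614} (2008), 73-115.
\medskip
\item{[K]} M. Kreck, {\it Surgery and duality}, Ann. of Math. (2) {\bf 149} (1999), 707-754.
\medskip
\item{[KW]} V. Kapovitch, B. Wilking, {\it Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\medskip
\item{[Li]} W.-Q. Li, {\it Positive Bakry-\'Emery Ricci curvature on homotopy spheres}, arXiv:2608.24394.
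\medskip
\item{[Lo]} J. Lott, {\it Some geometric properties of the Bakry-\'Emery-Ricci tensor}, Comment. Math. Helv. {\bf 78} (2003), 865-883.
\medskip
\item{[M]} K. H. Mayer, {\it $G$-invariante Morsefunktionen}, Manuscripta Math. {\bf 63} (1989), 99-114.
\medskip
\item{[O]} P. Ontaneda, {\it Riemannian hyperbolization}, Publ. Math. IH\'ES {\bf 131} (2020), 1-72.
\medskip
\item{[P]} G. Perelman, {\it Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in `Comparison Geometry', Cambridge University Press (1997), 157-163.
\medskip
\item{[RT]} P. Reiser, F. Tripaldi, {\it Surgery and positive Bakry-\'Emery Ricci curvature}, arXiv:2410.18859.
\medskip
\item{[S]} J. Salez, {\it Cutoff for non-negatively curved diffusions}, arXiv:2501.01304.
\medskip
\item{[SW]} C. Searle, F. Wilhelm, {\it How to lift positive Ricci curvature}, Geom. Topol. {\bf 19} (2015), 1409-1475.
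\medskip
\item{[SY]} J.-P. Sha, D.-G. Yang, {\it Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. {\bf 33} (1991), 127-137.
\medskip
\item{[Wa]} C. T. C. Wall, {\it Geometrical connectivity I}, J. London Math. Soc. (2) {\bf 3} (1971), 597-604.
\medskip
\item{[Wr]} D. J. Wraith, {\it $G$-manifolds with positive Ricci curvature and many isolated singular orbits}, arXiv:1211.3670.
\medskip
\item{[WZ]} W. Wang, J. Zhu, {\it The metric extension problem under positive and negative curvature conditions}, arXiv:2609.21518.
\par}

\end
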